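\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bA}{{\mathbf A}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{\bf Nowhere analytic interfaces are determined\\ by one plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a penetrable obstacle with constant refractive index in the plane, whose boundary is of class $C^{1,\alpha}$ and contains no analytic arc. We prove that the far-field pattern of any one plane wave, at any one wavenumber, determines the obstacle and its index among all simply connected homogeneous Lipschitz obstacles. In particular, a dense set of weakly singular points gives global uniqueness. The competing obstacle may have an analytic boundary which encloses every singular point. Corner scattering and free boundary methods give no information in that configuration, and it is the configuration of the recent counterexamples to uniqueness.

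\vspace{.2in}\noindent {\bf Keywords}: Uniqueness, inverse medium scattering, single far-field pattern, nowhere analytic interface, Schwarz function.
\end{abstract}

\section{Introduction}
By an \emph{obstacle} we mean a pair $(D,q)$, where $D\subset\R^2$ is a bounded, simply connected Lipschitz domain and $q>0$, $q\ne1$, is a constant refractive index. The exterior $D^e=\R^2\setminus\overline D$ has index one. Let $k>0$, and let the incident wave $u^{in}$ solve $\Delta u^{in}+k^2u^{in}=0$ in $\R^2$. The total field $u=u^{in}+u^{sc}\in H^2_{loc}(\R^2)$ is the unique solution of
\begin{equation}\label{Helm}
\Delta u+k^2\big(1+(q-1)\chi_D\big)u=0\quad\mbox{in }\R^2,\qquad
\lim_{r=|x|\to\infty}\sqrt r\,(\partial_ru^{sc}-iku^{sc})=0 .
\end{equation}
Its far-field pattern $u^\infty$ is defined by $u^{sc}(x)=r^{-1/2}e^{ikr}u^\infty(x/r)+O(r^{-3/2})$; see \cite{CK}. We study two questions.
\begin{description}
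\item[(i)] Which obstacles are determined, among all obstacles, by a single far-field pattern?
\item[(ii)] Can a singular interface be imitated by a smooth interface which surrounds it?
\end{description}

Singularities of $\partial D$ are known to force $u^\infty\not\equiv0$. This has been proved for
\begin{itemize}
\item corners, starting with Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS}; see also \cite{PSV,EH1,EH2};
\item weakly singular points of piecewise analytic interfaces, by Li, Hu and Yang \cite{LHY1,LHY2};
\item non-analytic points of Lipschitz interfaces at which $u^{in}\neq0$, by Cakoni and Vogelius \cite{CV} and by Salo and Shahgholian \cite{SS}.
\end{itemize}
A recent survey is \cite{CV2}. The same local arguments distinguish two obstacles $D_1,D_2$ if a singular point of one of them lies outside the other and can be reached from infinity; see \cite[Section 2]{LHY1}. Thus they give uniqueness when \emph{both} obstacles belong to a class such as the convex polygons \cite{EH1,HSV}. For impenetrable obstacles, non-analyticity of the boundary was used in a similar spirit by Honda, Nakamura and Sini \cite{HNS}.

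These arguments do not apply if $\overline{D_1}\subset D_2$ and $\partial D_2$ is analytic. Uniqueness can really fail in this situation: the recent paper \cite{N2} constructs nested, strictly convex, analytic homogeneous scatterers with the same far-field pattern for one plane wave. For sound-soft counterexamples see \cite{N1}. We show that an interface without analytic arcs cannot be concealed in this way.

\section{Main results}
\begin{definition}\label{def:NA}
A curve is called nowhere analytic if none of its subarcs is a regular real-analytic arc.
\end{definition}
Two examples, in polar coordinates and with $\epsilon>0$ small, are
\[
r=1+\epsilon\sum_{j\ge1}2^{-j}\max\{\sin(\theta-j),0\}^2,\qquad
r=1+\epsilon\sum_{j\ge1}e^{-2^{j/2}}\cos(2^j\theta).
\]
Both curves are strictly convex. The first is of class $C^{1,1}$, and its curvature jumps on a dense set. The second is of class $C^\infty$, and it is nowhere analytic by Hadamard's gap theorem.

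\begin{definition}\label{def:NR}
A total field $u$ is called non-real if $\operatorname{Re}u$ and $\operatorname{Im}u$ are linearly independent.
\end{definition}
The total field of a plane wave $e^{ikx\cdot d}$ is always non-real. Indeed, $\bar u=cu$ would imply that $ce^{ikx\cdot d}-e^{-ikx\cdot d}$ tends to zero at infinity.

\begin{theorem}\label{TH}
Let $(D_1,q_1)$ be an obstacle whose boundary is of class $C^{1,\alpha}$, $0<\alpha<1$, and nowhere analytic. Let $k>0$, and let $u^{in}$ be an incident wave whose total field for $(D_1,q_1)$ is non-real. If any obstacle $(D_2,q_2)$ has the same far-field pattern for $u^{in}$, then $D_2=D_1$ and $q_2=q_1$.
\end{theorem}

No smallness or convexity is assumed, and there are no exceptional wavenumbers, directions or indices. For plane waves the theorem has the following consequence.

\begin{corollary}\label{Cor}
If two different obstacles with $C^{1,\alpha}$ boundaries have the same far-field pattern for one plane wave, then each of the two boundaries contains an analytic arc.
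\end{corollary}

Theorem \ref{TH} follows from Lemma \ref{lem:vis}, which handles the visible part of $\partial D_1$, and Lemma \ref{lem:hid}, which handles the hidden part. The latter is the main contribution of this paper. We continue the Schwarz function of $\partial D_2$ until the complexified outer interface meets the inner one. At that place $\operatorname{Re}u$ and $\operatorname{Im}u$ supply two equations for the two curves, and these force an arc of $\partial D_1$ to be analytic.

Three ideas are borrowed. The complex form of the Helmholtz equation is due to Vekua \cite{V}. Reflection by means of ordinary differential equations goes back to Lewy \cite{L}. The use of Brownian paths in function theory is classical \cite{D}, and it was applied to the continuation of holonomy maps in \cite{H}.

\section{Visible interfaces are detected}
From now on we write $D=D_1$, $\Gamma=\partial D_1$ and $E=D_1^e$, and we assume the hypotheses of Theorem \ref{TH}. We place the origin in $E$. Put
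\[
z=x_1+ix_2,\qquad\zeta=x_1-ix_2,\qquad a=-k^2/4,\qquad b_1=aq_1 .
\]
For sets and functions we write $M^*=\{\bar z:z\in M\}$ and $f^*(z)=\overline{f(\bar z)}$, and similarly in several variables.

Since the indices are real, we may identify a complex field with the vector of its real and imaginary parts. Let $v=(v^1,v^2)$ be the total field in $E$, regarded in this way. Then $v_{z\zeta}=av$, while the total field in $D$ satisfies $u_{z\zeta}=b_1u$. The two fields have the same value and gradient on $\Gamma$. By unique continuation, $v^1$ and $v^2$ are linearly independent.

Both fields are of class $C^{2,\alpha}$ up to $\Gamma$. To see this, note that $u\in C^{1,\alpha}_{loc}(\R^2)$ and differentiate \eqref{Helm}. Locally, each first derivative of $u$ is the sum of a harmonic function, the volume potential of a bounded function, and a single layer potential with $C^\alpha$ density on $\Gamma$. Each term is $C^{1,\alpha}$ up to $\Gamma$ from either side.

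\subsection{Complex form of the transmission conditions}
Let $R_c(z,\zeta)=\sum_{j\ge0}(cz\zeta)^j/(j!)^2$. Let $h$ be either a $C^2$ function in the real plane $\zeta=\bar z$ or a holomorphic function of $(z,\zeta)$. For a path $\ell$ with fixed initial point and variable end point $(z,\zeta)$, define
\begin{equation}\label{Phi}
\Phi(Z)=\int_\ell R_c(z-Z,\zeta)\,h_z\,dz+h\,\partial_\zeta R_c(z-Z,\zeta)\,d\zeta,\qquad
P=h_z+(\partial_Z\Phi)(z).
\end{equation}
Thus $\Phi$ is an entire function of $Z$ which depends on the end point. At $Z=z$ the $Z$-derivative of the integrand equals $-c\zeta h_z\,dz-ch\,d\zeta$. Hence, as the end point moves,
\begin{equation}\label{dP}
dP=\big(h_{zz}-c\zeta h_z+(\partial_Z^2\Phi)(z)\big)\,dz+(h_{z\zeta}-ch)\,d\zeta .
\end{equation}

Suppose that $h_{z\zeta}=ch$ in a plane domain. Then the form in \eqref{Phi} is closed. By \eqref{dP}, $P=P_h(z)$ is a holomorphic function which continues along every path in that domain. It is $C^{1,\alpha}$ up to any arc of $\Gamma$ up to which $h$ is $C^{2,\alpha}$.

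Suppose in addition that $h$ and $v$ have the same Cauchy data on an arc. Along this arc we may compute $\Phi$ and $P_h$ from $v$, and \eqref{dP} gives
\begin{equation}\label{TE}
\bA\,dz+(a-c)\,v\,d\zeta=0,\qquad \bA:=v_{zz}-c\zeta v_z+(\partial^2_Z\Phi)(z)-P_h'(z).
\end{equation}

Now take $h=v$, $c=a$ and paths starting at $0$, and write $p=P_v$. Near the origin $v$ is holomorphic in $(z,\zeta)$. Integration along $\zeta=0$ shows that $p(z)=v_z(z,0)$. Comparing Taylor coefficients, we obtain Vekua's formula
\begin{equation}\label{Vekua}
v(z,\zeta)=v(0)R_a(z,\zeta)+\int_0^zR_a(z-t,\zeta)\,p(t)\,dt+\int_0^\zeta R_a(\zeta-t,z)\,p^*(t)\,dt .
\end{equation}
It continues $v(z,\zeta)$ along any pair of paths in $E$ and $E^*$. Every branch is locally $C^{2,\alpha}$ up to $z\in\Gamma$ and $\zeta\in\Gamma^*$. Conjugate paths give the physical field.

\subsection{A reflection lemma}
Let $I\subset\Gamma$ be a small arc around $z_0$, and let $n\in\C$ be the unit normal at $z_0$ pointing into $D$. For functions on $I$, a prime denotes the derivative with respect to $z$ along $I$. Set $s=\bar z$ on $I$.

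A \emph{state} is a $C^1$ map $Y$ from $I$ into a finite product of complex Banach spaces, which has $z$ and $s$ among its scalar components. Some scalar components $\xi$, including these two, are declared \emph{constrained}. Each of them must map $I$ into $\Gamma$ or into $\Gamma^*$, with $\xi'(z_0)\neq0$. The \emph{positive side} for $\xi$ is the side of that curve into which $\xi'(z_0)n$ points. It is $D$ for $z$. It is $E^*$ for $s$, because $s'(z_0)n=-\bar n$. Let $\cU$ be the set of points near $Y(z_0)$ whose constrained components lie on their positive sides.

\begin{definition}
A function on $I$ is called admissible if it has the form $\cF(Y)$, where $\cF$ is holomorphic in $\cU$ and $\alpha$-H\"older continuous in $\overline\cU$. We write $f\equiv0$ if $f$ is admissible.
\end{definition}
Sums, products and quotients with nonzero denominator of admissible functions are admissible. We shall freely shrink $I$ and move $z_0$ within $I$.

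\begin{lemma}\label{lem:ref}
If $Y'$ is admissible for some state $Y$, then $\Gamma$ contains an analytic arc.
\end{lemma}
\begin{proof}
Let $Y'=\cF(Y)$. For $x\in I$ close to $z_0$ consider the sector
\[
K_x=\{x+rne^{i\theta}:\ 0<r<\delta,\ |\theta|<\pi/4\},
\]
and put $L_x(z)=Y(x)+Y'(z_0)(z-x)$. Choose first $\eta>0$ and then $\delta$ small. For $z\in K_x$, the ball of radius $3\eta|z-x|$ around $L_x(z)$ then lies in $\cU$. By Cauchy's estimate and H\"older continuity,
\begin{equation}\label{Lip}
\|d\cF\|\le C|z-x|^{\alpha-1}\quad\mbox{on the concentric ball of radius }2\eta|z-x|.
\end{equation}
Consider the holomorphic maps $y$ on $K_x$ with $\|y(z)-L_x(z)\|\le\eta|z-x|$. The operator $y\mapsto Y(x)+\int_x^z\cF(y(t))\,dt$ preserves this set. By \eqref{Lip} it is a contraction for the distance $\sup\|y_1-y_2\|/|z-x|$. Its fixed point $Y_x$ satisfies
\[
\frac{dY_x}{dz}=\cF(Y_x),\qquad Y_x(z)=Y(x)+Y'(x)(z-x)+O(|z-x|^{1+\alpha}).
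\]

Fix $z\in K_x$, and let $\tilde x\in I$ with $\epsilon=|\tilde x-x|$ small. For a large $M$ independent of $\epsilon$, the part of the segment $[x,z]$ at distance at least $M\epsilon$ from $x$ lies in $K_{\tilde x}$. On this part both $Y_x$ and $Y_{\tilde x}$ take values in the balls of \eqref{Lip}. At its first point they differ by $O(\epsilon^{1+\alpha})$, since $Y\in C^{1,\alpha}$. The bound \eqref{Lip} is integrable, so Gronwall's inequality gives $Y_{\tilde x}(z)-Y_x(z)=O(\epsilon^{1+\alpha})$. Therefore $Y_x(z)$ is locally constant in $x$.

For $z$ near $z_0$ the set $\{x:z\in K_x\}$ is an arc. Hence the maps $Y_x$ define one holomorphic map on the $D$-side of $I$ near $z_0$, with boundary values $Y$. Its $s$-component $\sigma$ satisfies $\sigma(z)=\bar z$ on $I$. Let $\varphi$ map the upper half-disc conformally onto such a one-sided neighborhood, with the diameter going to a subarc of $I$. Then $t\mapsto\overline{\sigma(\varphi(\bar t))}$ continues $\varphi$ across the diameter. Near a point where $\varphi'\ne0$ the subarc is analytic.
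\end{proof}

We next construct the \emph{basic state} $X=(z,s,p,F,G)$. Here $p$ is any fixed branch near $z_0$, and
\[
F(Z,W)=\int_{z_0}^zR_a(Z-t,W)\,p(t)\,dt .
\]
The component $G$ is the function $\Phi$ of \eqref{Phi} for $c=b_1$ and $h=v$, integrated along $I$ from $z_0$ to $z$. We regard these entire functions as elements of the Bergman space of a sufficiently large bidisc or disc.

By \eqref{Vekua}, every branch of $v$ which uses this branch of $p$ can be written as $v=H(z,\zeta)$ with $H=v^0+F$. The function $v^0(Z,W)$ is fixed, entire in $Z$ and holomorphic in $W\in E^*$. Since $F'=R_a(Z-z,W)p$, we have
\begin{equation}\label{eval}
v=H,\quad v_\zeta=H_W,\quad v_z=p+H_Z,\quad v_{zz}=p'+a\zeta p+H_{ZZ}\qquad\mbox{at }(Z,W)=(z,\zeta).
\end{equation}
In particular, the physical values of $v$, $v_\zeta$, $v_z$ and $v_{zz}-p'$ at $(z,s)$ are admissible. For the interior field $u$, the function $P_u'$ is holomorphic in $D$ and H\"older continuous up to $I$, so it is admissible too. Thus \eqref{TE} gives
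\begin{equation}\label{J}
p'+(a-b_1)\,v(z,s)\,s'\equiv0 .
\end{equation}
Together with the definitions of $F$ and $G$, this shows that
\begin{equation}\label{basic}
dX=\cF_0(X)\,dz+\cF_1(X)\,ds
\end{equation}
with admissible coefficients. Since $\Gamma$ is nowhere analytic, Lemma \ref{lem:ref} yields a contradiction whenever $s'$ is admissible. The same is true for an enlarged state, provided that the new components also have admissible derivatives.

\subsection{Consequences}
\begin{lemma}\label{lem:vis}
Let $I$ be any arc of $\Gamma$.
\begin{description}
\item[(a)] No nontrivial real linear combination of $v^1$ and $v^2$ vanishes identically on $I$.
\item[(b)] Let $g$ be holomorphic on the $E$-side of $I$ and $C^{1,\alpha}$ up to $I$, with values in $\C^2\setminus\{0\}$ on $I$. Then $\det(g,v)$ does not vanish identically on $I$.
\item[(c)] The field $v$ does not extend across $I$ as a solution of $v_{z\zeta}=av$.
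\item[(d)] If $b\ne b_1$, no solution of $h_{z\zeta}=bh$ on the $D$-side of $I$, of class $C^{2,\alpha}$ up to $I$, has the Cauchy data of $v$ on $I$.
\end{description}
\end{lemma}
\begin{proof}
In each case we assume the contrary and show that $s'$ is admissible.

(a) Let $f$ be such a combination. By unique continuation $\nabla f\neq0$ at some point of $I$. Near that point $s'=-f_z/f_\zeta$.

(b) By (a) we may assume that $v^1\neq0$ on $I$. Then $g^1\neq0$ on $I$, and $\chi=g^2/g^1$ coincides there with the real function $\rho=v^2/v^1$. Hence $\rho(z,s)=\chi^*(s)$ on $I$, and
\[
\rho_z=\big((\chi')^*(s)-\rho_\zeta\big)\,s' .
\]
Both $\rho_z$ and the coefficient of $s'$ are admissible, because $\chi^*$ is holomorphic on the $E^*$-side. By (a), $\rho$ is not constant on $I$. So $\rho_z\ne0$ at some point, and there the coefficient of $s'$ is nonzero as well.

(c) In this case $p$ continues holomorphically across $I$, so $p'\equiv0$. Now use \eqref{J} at a point where $v\ne0$.

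(d) Add to $X$ the function $\Phi$ of \eqref{Phi} with $c=b$. Then \eqref{TE} gives $p'+(a-b)v(z,s)s'\equiv0$. Subtracting \eqref{J}, we get $v(z,s)s'\equiv0$. Near a point where $v\neq0$, it follows that $s'$ and $\Phi'$ are admissible.
\end{proof}

\section{Hidden interfaces are detected}
\begin{lemma}\label{lem:hid}
Let $\Omega\subset\R^2$ be a domain which meets $\Gamma$, let $\gamma\subset\Omega\cap E$ be an analytic arc, and let $b\neq a$ be real. Then no solution of $w_{z\zeta}=bw$ in $\Omega$ has the same Cauchy data as $v$ on $\gamma$.
\end{lemma}

We first deduce the theorem. We use the following known local result; see \cite{CV,SS}, which rest on \cite{Ca,KN}. Let $U$ be a Lipschitz domain, $x_0\in\partial U$, and $q\neq1$ a positive constant. Suppose that, near $x_0$, we have $\Delta f+k^2f=0$ and $\Delta h+k^2(1+(q-1)\chi_U)h=0$, with $h\in H^2$ and $h=f$ outside $U$. If $f(x_0)\ne0$, then $\partial U$ is analytic near $x_0$.

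\begin{proof}[Proof of Theorem \ref{TH}]
Let $u_1,u_2$ be the two total fields. By Rellich's lemma they coincide in the unbounded component $\mathcal G$ of $\R^2\setminus\overline{D_1\cup D_2}$. If a point of $\partial\mathcal G$ were outside $\overline{D_2}$, then $u_2$ would extend $v$ across an arc of $\Gamma$, contrary to Lemma \ref{lem:vis}(c). Since $D_2^e$ is connected, we obtain $\mathcal G=D_2^e$, and so $D_1\subset D_2$.

Suppose that $D_1\ne D_2$. Neither of two different Jordan curves contains the other. Hence $D_2$ meets $\Gamma$, and some arc of $\partial D_2$ lies in $E$. This arc has an analytic subarc $\gamma$. If $u_1$ does not vanish identically on it, this follows from the result just quoted. Otherwise the arc lies in the nodal set of $v^1$, whose singular points are isolated.

By the theorems of Cauchy--Kovalevskaya and Holmgren, $u_2|_{D_2}$ extends as a solution to the union $\Omega$ of $D_2$ and a small neighborhood of a point of $\gamma$. This contradicts Lemma \ref{lem:hid} with $b=aq_2$. Therefore $D_1=D_2$, and Lemma \ref{lem:vis}(d) gives $q_1=q_2$.
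\end{proof}

In the rest of this section we suppose that $w$ exists and derive a contradiction.

\subsection{Continuation of the Schwarz function}
{\bf Step 1:} A differential equation. Place the origin on $\gamma$. Let $S$ be the Schwarz function of $\gamma$, that is, the holomorphic function near $0$ with $S(z)=\bar z$ on $\gamma$. Define $\Phi$ by \eqref{Phi} with $c=b$ and $h=v$, integrating from the origin along the complex curve $\zeta=S(z)$. The relation \eqref{TE} extends from $\gamma$ by analyticity:
\begin{equation}\label{outer}
\bA+(a-b)\,v(z,S)\,S'=0,\qquad \bA=v_{zz}-bSv_z+(\partial_Z^2\Phi)(z)-P_w'(z).
\end{equation}
There are two situations.
\begin{itemize}
\item \emph{Non-nodal:} $v$ does not vanish identically on $\gamma$. Choose the origin and $j$ so that $v^j(0)\ne0$. Put $A=\bA^j$ and $B=(a-b)v^j$.
\item \emph{Nodal:} $v=0$ on $\gamma$, and hence $v(z,S(z))=0$. Choose the origin so that $\nabla v^1(0)\neq0$. Put $A=v^1_z$ and $B=v^1_\zeta$.
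\end{itemize}
In both situations $A$ and $B$ are holomorphic functions of $(z,S,\Phi)$, and
\begin{equation}\label{ODE}
A\,dz+B\,dS=0,\qquad d\Phi=R_b(z-Z,S)\,v_z\,dz+v\,(\partial_\zeta R_b)(z-Z,S)\,dS .
\end{equation}
Since $|S'(0)|=1$, both $A$ and $B$ are nonzero at the origin. We regard \eqref{ODE} as an ordinary differential equation, with $\Phi$ in the Bergman space of a large disc. Its coefficients continue along all paths with $z\in\Omega\cap E$ and $S\in E^*$. Their branches are locally $\alpha$-H\"older continuous up to $z\in\Omega\cap\Gamma$ and $S\in\Gamma^*$. The identity \eqref{outer} persists under continuation of the solution, and so does $v(z,S)=0$ in the nodal situation.

\medskip\noindent
{\bf Step 2:} A path along which the solution has a limit. Choose a bounded domain $\Omega_0$ with $\overline{\Omega_0}\subset\Omega$ which contains $0$ and a point of $\Gamma$. Let $z_t$ be planar Brownian motion started at $0$, and let $T<\infty$ be its exit time from $\Omega_0\cap E$. Since $\Omega_0\cap D$ is open and nonempty, the event $z_T\in\Omega_0\cap\Gamma$ has positive probability.

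Let $\tau\le T$ be the supremum of the times up to which the solution of \eqref{ODE} continues along $z_t$ with $S\in E^*$ and $AB\ne0$. For $t<\tau$, the values $S_t,\Phi_t,A_t,B_t$ are locally holomorphic functions of $z_t$, so they are continuous local martingales. We use three standard facts (see \cite{D} and \cite[Chapters IV and V]{RY}).
\begin{itemize}
\item A scalar process $f_t$ of this kind is a planar Brownian motion run with the clock $\int_0^t|f'|^2$.
\item Planar Brownian motion visits every disc and does not converge. It almost surely misses any given point other than its starting point.
\item A continuous local martingale converges almost surely on the event that its quadratic variation is finite. By stopping and Doob's inequality, this also holds in a Hilbert space.
\end{itemize}

The following assertions hold almost surely. As $S_t$ avoids the open set $D^*$, we have $\int_0^\tau|S'|^2\,dt<\infty$, and $S_t$ has a finite limit $S_\tau$. Both $z_t$ and $S_t$ therefore stay eventually in small, possibly one-sided, neighborhoods of their limits. There the branches of $v$ and $P_w$ no longer change. Consequently $\|\Phi'\|\le C(1+|S'|)$ on $[0,\tau)$, with $C$ depending on the path, and so $\Phi_t$ converges. It follows that $A_t$ and $B_t$ converge. Their clocks must then be finite, so their limits are points on Brownian paths started away from zero. Hence
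\begin{equation}\label{nonzero}
A_\tau\neq0,\qquad B_\tau\ne0 .
\end{equation}
We fix one path with these properties and with $z_T\in\Omega_0\cap\Gamma$. The rest of the proof is deterministic.

\medskip\noindent
{\bf Step 3:} The solution reaches an arc of $\Gamma$. By \eqref{nonzero}, near $(z_\tau,S_\tau,\Phi_\tau)$ we may use either $z$ or $S$ as the independent variable in \eqref{ODE}, and the right-hand side is bounded. So a solution which starts close to this point continues along any short path, until $z$ reaches $\Gamma$ or $S$ reaches $\Gamma^*$. If $z_\tau\in E$ and $S_\tau\in E^*$, it would continue beyond the time $\tau<T$, which is impossible.

Suppose that $z_\tau\in\Gamma$. Let $N\subset\Omega\cap E$ be a small star-shaped one-sided neighborhood of $z_\tau$. Continue the solution from a point $z_t\in N$, with $t$ close to $\tau$, to the center of $N$, and then along the rays from the center. If $S$ never reaches $\Gamma^*$, the solution is holomorphic in $N$. It is Lipschitz continuous, and therefore $C^{1,\alpha}$ up to $\Gamma$ by \eqref{ODE}. Passing to a subarc $I\subset\Omega\cap\Gamma$, we obtain one of two cases:

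\smallskip
Case 1: $S(I)\subset E^*$;\qquad\qquad Case 2: $S(I)\subset\Gamma^*$.
\smallskip

Otherwise we arrive at a limit point with $z\in\Omega\cap E$, $S\in\Gamma^*$ and $AB\ne0$. The same is true if $z_\tau\in E$. We then take $\zeta=S$ as the independent variable and repeat the construction. This gives

\smallskip
Case 3: $z$ and $\Phi$ are holomorphic functions of $\zeta$ on the $E^*$-side of an arc $I^*\subset\Gamma^*$. They are $C^{1,\alpha}$ up to $I^*$, and $z$ stays close to a point of $\Omega\cap E$.
\smallskip

In all three cases $AB\ne0$ up to the arc. We now exclude them in turn.

\subsection{Proof of Lemma \ref{lem:hid} in Case 1}\label{sub1}
Form the basic state on $I$ with the branch of $p$ that occurs in $v(z,S)$. Add $S$ and $\Phi$ as unconstrained components. By \eqref{eval}, the values of $v$, $v_\zeta$, $v_z$ and $v_{zz}-p'$ at $(z,S)$ are admissible. So is $P_w'$, because $w$ solves its equation on both sides of $I$. Thus \eqref{outer} reads $p'+(a-b)v(z,S)S'\equiv0$. Subtracting this from \eqref{J}, we get
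\begin{equation}\label{two}
(a-b_1)\,v(z,s)\,s'-(a-b)\,v(z,S)\,S'\equiv0 .
\end{equation}

In the non-nodal situation, apply Lemma \ref{lem:vis}(b) to $g(z)=v(z,S(z))$, which is nonzero because $B\ne0$. The vectors $v(z,s)$ and $v(z,S)$ are linearly independent at some point of $I$. Near that point \eqref{two} shows that $s'$ and $S'$ are admissible.

In the nodal situation, $S'=-v^1_z/v^1_\zeta$ is admissible and $v(z,S)=0$. Then \eqref{two} shows that $s'$ is admissible near a point where $v(z,s)\ne0$. Such a point exists by Lemma \ref{lem:vis}(a).

In either situation the whole state has an admissible derivative, by \eqref{basic} and \eqref{ODE}. By Lemma \ref{lem:ref}, $\Gamma$ contains an analytic arc, which is a contradiction.

\subsection{Proof of Lemma \ref{lem:hid} in Case 2}
Now $z\mapsto\overline{S(z)}$ maps $I$ onto a second arc $\tilde I\subset\Gamma$, and we reflect across both arcs at once. Let $X$ be as in Case 1. Let $\tilde X$ be the basic state on $\tilde I$, formed with the branch of $p$ whose conjugate occurs in the last integral of \eqref{Vekua} for $v(z,S)$. Evaluate $\tilde X$ at $\overline{S(z)}$ and conjugate it, applying $f\mapsto f^*$ to the function-valued components. This gives a map
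\[
X^\sharp=(S,s^\sharp,p^\sharp,F^\sharp,G^\sharp)\quad\mbox{on }I,\qquad s^\sharp=\overline{S(z)}=S^*(s).
\]
We use the state $(X,X^\sharp,\Phi)$, with the constrained components $z,s,S,s^\sharp$.

We have $S'\ne0$, and $S$ maps the $E$-side of $I$ into $E^*$. Hence the positive side is $D^*$ for $S$, and it is $E$ for $s^\sharp$. These are the conjugates of the positive sides for $\tilde X$. Therefore the conjugate of \eqref{basic} on $\tilde I$,
\begin{equation}\label{sharp}
(X^\sharp)'=\tilde\cF_0^*(X^\sharp)\,S'+\tilde\cF_1^*(X^\sharp)\,(S')^*(s)\,s',
\end{equation}
has admissible coefficients. Here $(S')^*$ is a fixed function, holomorphic on the $E^*$-side of $I^*$ and H\"older continuous up to $I^*$.

By \eqref{Vekua}, the formulas \eqref{eval} hold at $(z,S)$ with
\[
H(Z,W)=e(Z,W)+F(Z,W)+F^\sharp(W,Z),
\]
where $e$ is a fixed entire function, except that now $v_\zeta=p^\sharp+H_W$. Hence the values of $v$, $v_\zeta$, $v_z$ and $v_{zz}-p'$ at $(z,S)$ are again admissible, and \eqref{two} holds. The argument of Subsection \ref{sub1} shows that $s'$ and $S'$ are admissible on a subarc. By \eqref{basic}, \eqref{ODE} and \eqref{sharp}, Lemma \ref{lem:ref} applies and gives a contradiction.

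\subsection{Proof of Lemma \ref{lem:hid} in Case 3}
Apply the involution $(z,\zeta)\mapsto(\bar\zeta,\bar z)$. By \eqref{Vekua}, it takes branches of $v$ to conjugates of branches of $v$. Our complex curve becomes a graph over the $E$-side of $I$, which we again denote by $\zeta=S(z)$. The values of $S$ are now close to a point of $\Omega^*\cap E^*$. Form the basic state with the corresponding branch of $p$, and add $S$ as an unconstrained component.

We shall find an admissible function $g$, satisfying the hypotheses of Lemma \ref{lem:vis}(b), such that
\begin{equation}\label{det}
\det(g,p')\equiv0 .
\end{equation}
In the next two paragraphs, $v$ and its derivatives are evaluated at $(z,S)$.

In the nodal situation $v_z+v_\zeta S'=0$, so $S'$ is admissible and $\det(v_\zeta,v_z)=0$. Differentiating this identity and using \eqref{eval}, we obtain \eqref{det} with $g=v_\zeta\neq0$.

In the non-nodal situation we also add $\Psi=\Phi^*$ to the state. The conjugates of \eqref{outer} and \eqref{ODE} are
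\begin{gather*}
g\,S'+(a-b)v=0,\qquad g:=v_{\zeta\zeta}-bzv_\zeta+(\partial_Z^2\Psi)(S)-(P_w')^*(S),\\
\Psi'=R_b(S-Z,z)\,v_\zeta\,S'+v\,(\partial_\zeta R_b)(S-Z,z),
\end{gather*}
and $g^j\ne0$ because $A\neq0$. Call a function \emph{regular} if it is a holomorphic function of $(z,S,F,\Psi)$ in a full neighborhood. Then $v$, $v_\zeta$, $g$, $S'$ and $\Psi'$ are regular. When we differentiate a regular function, the only term which may fail to be regular comes from $F'=R_a(Z-z,W)p$. In particular the derivative is admissible. Since $R_a(0,W)=1$, this term equals $p$ for $v$, and it vanishes for $v_\zeta$ and $v_{\zeta\zeta}$. Thus $v'-p$ and $g'$ are regular. Differentiating $\det(g,v)=0$ once, we see that $\det(g,p)$ is regular. A second differentiation gives \eqref{det}.

In both situations $g$ is holomorphic on the $E$-side of $I$ and $C^{1,\alpha}$ up to $I$, and the added components have admissible derivatives. Combining \eqref{det} with \eqref{J}, we obtain
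\[
\det\big(g,v(z,s)\big)\,s'\equiv0 .
\]
By Lemma \ref{lem:vis}(b) the determinant is nonzero at some point of $I$. Near that point $s'$ is admissible, and Lemma \ref{lem:ref} gives a contradiction. This completes the proof of Lemma \ref{lem:hid}. \qed

\section{Concluding remarks}
Lemma \ref{lem:hid} uses the competing medium only in a neighborhood of one path, which leads from an arc of its boundary to a point of $\Gamma$. The index of the competitor has to be constant there, but its structure elsewhere plays no role in that lemma. The independence of $\operatorname{Re}u$ and $\operatorname{Im}u$ is what allows us to solve \eqref{two} for both $s'$ and $S'$. We make no claim for total fields which are multiples of a real function.

The examples of \cite{N2} show that uniqueness from one plane wave can fail for analytic interfaces. Theorem \ref{TH} does not decide the intermediate case of a piecewise analytic interface with finitely many singular points, such as a polygon, when the competitor is arbitrary. In that case the continuation of Section 4 may pass through an analytic arc without any contradiction. Disconnected competitors and the three-dimensional problem are also not covered.

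\end{document}
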